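\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\eps{\varepsilon}
\def\diff{\mathrm{Diff}^1(M)}
\def\ind{\operatorname{ind}}

\title{Domination is necessary in the Pesin theory of $C^1$-generic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the stable and unstable manifolds of typical hyperbolic measures of $C^1$-generic diffeomorphisms, dissipative or volume-preserving, in any dimension. On every non-trivial homoclinic class, a typical hyperbolic measure has only the invariant manifolds that come from the dominated splitting of the class. No other point converges to a typical orbit, either exponentially or at any speed fixed in advance.

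This gives a converse to the $C^1$ stable manifold theorem stated by Ma\~n\'e and proved by Abdenur, Bonatti and Crovisier. It also shows that Pesin's theorem fails for some locally generic robustly transitive diffeomorphisms, and for every generic area-preserving surface diffeomorphism that is not Anosov.
\end{abstract}

\section{Introduction}

Pesin's stable manifold theorem \cite{Pe} assumes that the derivative is H\"older continuous. At the 1982 ICM, Ma\~n\'e \cite{M} asserted that for $C^1$ diffeomorphisms this assumption can be exchanged for domination of the Oseledets splitting. Abdenur, Bonatti and Crovisier \cite{ABC} proved his assertion. They also showed that, for a $C^1$-generic diffeomorphism, it applies to the ergodic measures that are generic in the weak topology.

Those measures are special: they have a single Lyapunov exponent in each bundle of the finest dominated splitting of their support. The theory says nothing about measures with exponents of both signs inside one bundle. It is natural to ask how much of Pesin's theorem survives for them.

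Two negative results are known. Pugh \cite{Pu} built a $C^1$ diffeomorphism with a hyperbolic orbit that has no invariant manifolds. Bonatti, Crovisier and Shinohara \cite{BCS}, in the work closest to ours, found an open set of diffeomorphisms of any $3$-manifold whose generic elements have hyperbolic measures with trivial stable and unstable sets. They also gave a non-generic example on surfaces. Their measures live on adding machines enclosed in nested attracting and repelling regions. This mechanism has two limitations.

\begin{itemize}
\item \textbf{It requires trapping regions.} It cannot act inside a homoclinic class, nor for a transitive or volume-preserving diffeomorphism.
\item \textbf{It requires a neutral Jacobian.} A measure whose exponents have a non-zero sum cannot be carried by a uniquely ergodic set with both kinds of neighborhoods.
\end{itemize}

It therefore left open whether the failure of Pesin theory is confined to certain wild dynamics. We show that it occurs in \emph{every homoclinic class} of a generic diffeomorphism where Ma\~n\'e's hypothesis is not satisfied. ``Typical'' will refer to the topology on ergodic measures that records the Lyapunov exponents together with the weak topology. The results are of three kinds.

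\begin{itemize}
\item[a)] \textbf{A complete description.} \emph{For a typical measure of a homoclinic class, every Pesin stable set, at every rate, is one of the manifolds associated to the dominated splitting of the class} (Theorem~\ref{t.main}).

\item[b)] \textbf{A dichotomy.} \emph{Either the class is dominated at the index of the saddle, and all hyperbolic measures of that index satisfy Pesin's theorem, or typical ones violate it on both the stable and the unstable side} (Corollary~\ref{c.dichotomy}).

\item[c)] \textbf{Transitive and conservative dynamics.} \emph{A generic area-preserving surface diffeomorphism that is not Anosov has hyperbolic measures of full support whose Pesin stable and unstable sets are single points} (Corollary~\ref{c.trivial}). The theorem also fails for some locally generic robustly transitive diffeomorphisms (Remark~\ref{r.examples}).
\end{itemize}

In place of trapping regions we use a periodic orbit whose dynamics is different at two scales. At an intermediate scale, its homoclinic excursions permute the eigendirections of a saddle, so that a contracted vector is later expanded. At a much smaller scale the permutations are broken, and the orbit keeps the exponents of the saddle. That a lack of domination allows one to permute eigendirections is an idea of Bonatti, D\'\i az and Pujals \cite{BDP}. The use of Baire's theorem in spaces of measures follows Sigmund \cite{S} and \cite{ABC}.

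Our conclusion is weaker than that of \cite{BCS} in one respect: we exclude convergence at any prescribed speed, whereas they exclude all asymptotic points. We also do not settle the two problems posed in \cite{ABC}, namely the density of periodic measures in non-isolated homoclinic classes and the conjecture on forward irregular points.

\section{Preliminaries}

\subsection{General definitions}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. We write $\cD$ for either $\diff$ or its subspace of diffeomorphisms preserving a given smooth volume. In the second case, all charts and linear maps between tangent spaces are taken to preserve volume. A property is \emph{generic} if it holds on a residual subset of $\cD$.

The \emph{index} $\ind(p)$ of a hyperbolic periodic point $p$ is its stable dimension. Let $\Sigma(p)$ be the set of hyperbolic periodic orbits homoclinically related to the orbit of $p$. The closure of their union is the \emph{homoclinic class} $H(p)$. It is \emph{non-trivial} if it is not a single orbit. The invariant probability on a periodic orbit $q$ is denoted by $\mu_q$.

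The \emph{Lyapunov vector} of an ergodic measure is $L(\mu)=(\lambda_1\le\dots\le\lambda_d)$. The measure is \emph{hyperbolic} if no $\lambda_j$ vanishes; its index is then the number of negative exponents. For $a\ge0$, the \emph{Pesin stable set of rate $a$} is
\[
W^s_a(x)=\Big\{y\in M:\ \limsup_{n\to+\infty}\tfrac1n\log d(f^nx,f^ny)<-a\Big\}.
\]
The sets $W^u_a(x)$ are defined using $f^{-1}$. If $f$ is $C^{1+\alpha}$, then $W^s_a(x)$ is almost surely an immersed manifold whose dimension is the number of exponents below $-a$ \cite{Pe,R}.

\subsection{Dominated splittings and invariant manifolds}

An invariant splitting $E\oplus E'$ over a compact invariant set is \emph{$l$-dominated} if $\|Df^lu\|\le\frac12\|Df^lv\|$ for all unit vectors $u\in E_x$ and $v\in E'_x$. It is \emph{dominated} if this holds for some $l$. Dominated splittings are continuous and persist under perturbation. There is a \emph{finest} dominated splitting $F_1\oplus\dots\oplus F_k$, none of whose bundles can be split further. For any ergodic measure, the exponents in $F_i$ are smaller than those in $F_{i+1}$. See \cite[Appendix B]{BDV}.

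\begin{theorem}[{\cite[Lemma 8.4 and Proposition 8.9]{ABC}}]\label{t.abc}
Let $\mu$ be an ergodic measure of a $C^1$ diffeomorphism, with a dominated splitting $E\oplus E'$ over its support. Let $\lambda^+$ be its largest exponent in $E$ and $\lambda^-$ its smallest exponent in $E'$.
\begin{enumerate}
\item For every $\eps>0$ and all large $N$, at almost every $x$,
\[
\lim_{n\to\infty}\frac1{nN}\sum_{\ell<n}\log\|Df^N|_{E(f^{\ell N}x)}\|<\lambda^++\eps .
\]
\item If $\lambda^+<0$, then through almost every $x$ there passes an injectively immersed $C^1$ manifold $W^E(x)$ of dimension $\dim E$, tangent to $E_x$. For every $\lambda\le0$ in $(\lambda^+,\lambda^-)$,
\[
W^E(x)=\{y:\ e^{-\lambda n}d(f^nx,f^ny)\to0\}.
\]
\end{enumerate}
\end{theorem}

When $E=\{0\}$ we put $W^E(x)=\{x\}$.

\subsection{Perturbation tools}

In the next two lemmas $\eps$ is small, and the constant in $O(\eps)$ depends only on $M$ and on a bound for $\|Df^{\pm1}\|$. The volume-preserving versions are proved in \cite{BCF}.

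\begin{lemma}[Franks' lemma with linearization \cite{F,BCF}]\label{l.franks}
Let $f\in\cD$, let $X$ be a finite set, and fix charts at the points of $X\cup f(X)$. For $x\in X$, let $A_x\colon T_xM\to T_{f(x)}M$ be $\eps$-close to $Df(x)$. Then there is $g\in\cD$, $O(\eps)$-close to $f$ in the $C^1$ topology, such that:
\begin{itemize}
\item $g=f$ on $X$ and outside an arbitrarily small neighborhood of $X$;
\item near each $x\in X$, the map $g$ is affine in the charts, with derivative $A_x$.
\end{itemize}
\end{lemma}

\begin{lemma}[Gourmelon \cite{G3}; see also \cite{BCF}]\label{l.gourmelon}
Let $q$ be a hyperbolic periodic orbit of $f\in\cD$, homoclinically related to another orbit $p$. Let $(A_x^\sigma)_{x\in q}$, $\sigma\in[0,1]$, be a continuous path of linear maps that starts at $Df$ and remains $\eps$-close to it. Assume that their product along $q$ is hyperbolic for every $\sigma$.

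Then there is $g\in\cD$, $O(\eps)$-close to $f$, equal to $f$ on $q$ and outside an arbitrarily small neighborhood of $q$, such that $Dg(x)=A^1_x$ for $x\in q$ and $q$ is still homoclinically related to $p$.
\end{lemma}

\begin{lemma}[Bonatti--Gourmelon--Vivier \cite{BGV}]\label{l.bgv}
Given $d$, $C$ and $\eps>0$, there are $l$ and $n_*$ with the following property. Consider a periodic sequence of linear isomorphisms of Euclidean spaces of dimension at most $d$, bounded by $C$ together with their inverses. If its period exceeds $n_*$ and it has no $l$-dominated splitting, then it has an $\eps$-perturbation whose product over the period has all its eigenvalues of the same modulus.
\end{lemma}

\section{The Main Results}

\subsection{The measures attached to a saddle}

Let $\cM$ be the space of probabilities on $M$ with the weak topology. Define
\[
\cL(p)=\overline{\{(\mu_q,L(\mu_q)):\ q\in\Sigma(p)\}}\subset\cM\times\RR^d .
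\]
Let $\cE(p)$ be the set of ergodic measures $\mu$ with $(\mu,L(\mu))\in\cL(p)$, with the topology induced by $\cL(p)$. These measures are supported in $H(p)$. By Lemma~\ref{l.baire} below, $\cE(p)$ is a Baire space. A property holds for the \emph{typical} $\mu\in\cE(p)$ if it holds on a residual subset.

If $f\in\diff$ is generic and $H(p)$ is isolated, then $\cE(p)$ contains every hyperbolic ergodic measure on $H(p)$ of index $\ind(p)$. Indeed, such a measure is approximated, together with its support and exponents, by periodic orbits \cite[Theorem 3.8]{ABC}. These orbits lie in $H(p)$, and generically the saddles of the same index in one class are homoclinically related.

\subsection{The invariant manifolds of typical measures}

Let $F_1\oplus\dots\oplus F_k$ be the finest dominated splitting over $H(p)$. For an ergodic measure $\mu$ on $H(p)$ and $a\ge0$, let $E_a$ be the sum of those $F_i$ in which \emph{all} the exponents of $\mu$ are smaller than $-a$.

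\begin{theorem}\label{t.main}
Fix a sequence of positive numbers $\delta_n\to0$. Let $f\in\cD$ be generic and let $H(p)$ be a non-trivial homoclinic class of $f$. Then the typical $\mu\in\cE(p)$ has the following properties.
\begin{itemize}
\item[i)] It is hyperbolic of index $\ind(p)$, and its support is $H(p)$.
\item[ii)] For $\mu$-almost every $x$ and every $a\ge0$, one has $W^s_a(x)=W^{E_a}(x)$.
\item[iii)] For $\mu$-almost every $x$, every point $y$ with $d(f^nx,f^ny)=O(\delta_n)$ belongs to $W^{E_0}(x)$.
\end{itemize}
The same statements hold simultaneously for $f^{-1}$.
\end{theorem}

Thus one exponent at least $-a$ in a bundle $F_i$ removes the whole bundle from $W^s_a(x)$, however strongly the other directions of $F_i$ are contracted. There is no assumption on the Jacobian, on the other saddles of the class, or on its being isolated.

\subsection{A converse to Ma\~n\'e's theorem}

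\begin{corollary}\label{c.dichotomy}
Let $f\in\cD$ be generic and $H(p)$ non-trivial. Exactly one of the following holds.
\begin{enumerate}
\item There is a dominated splitting $E\oplus E'$ over $H(p)$ with $\dim E=\ind(p)$. For every hyperbolic ergodic measure on $H(p)$ of index $\ind(p)$, the sets $W^s_0(x)$ and $W^u_0(x)$ are almost surely manifolds of dimensions $\ind(p)$ and $d-\ind(p)$.
\item There is no such splitting. For the typical $\mu\in\cE(p)$, almost surely
\[
\dim W^s_0(x)<\ind(p)\qquad\text{and}\qquad\dim W^u_0(x)<d-\ind(p).
\]
\end{enumerate}
\end{corollary}

\begin{corollary}\label{c.trivial}
Let $f\in\cD$ be generic and let $H(p)$ be a non-trivial class with no dominated splitting. Then the typical $\mu\in\cE(p)$ is hyperbolic, has support $H(p)$, and satisfies
\[
W^s_0(x)=W^u_0(x)=\{x\}\quad\text{for $\mu$-almost every $x$.}
\]
In particular, a generic area-preserving diffeomorphism of a closed surface is either Anosov or has such measures with full support.
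\end{corollary}

\begin{remark}\label{r.examples}
In $\diff$, the second alternative of Corollary~\ref{c.dichotomy} implies that a homoclinic tangency of $p$ can be created by an arbitrarily small perturbation \cite{G2}. It occurs in robustly transitive systems. For instance, Bonatti and Viana \cite{BV} give examples whose finest dominated splitting has two bundles and which have saddles of different indices; see also \cite[Remark 7.5]{ABC}. One of these indices is not the dimension of the first bundle.
\end{remark}

\subsection{Layout of the Paper}

\begin{itemize}
\item Section~\ref{s.reduction} reduces the theorem to an upper bound for the measure of certain closed sets.
\item Section~\ref{s.model} builds homoclinic orbits that permute the eigendirections of a saddle.
\item Section~\ref{s.periodic} uses them to create periodic orbits satisfying that bound.
\item Section~\ref{s.proofs} contains the genericity arguments and the proofs of the results above.
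\end{itemize}

\section{Typical Measures and Converging Orbits}\label{s.reduction}

\subsection{The Baire property}

\begin{lemma}\label{l.baire}
The pairs $(\mu,L)\in\cL(p)$ with $\mu$ ergodic and $L=L(\mu)$ form a dense $G_\delta$ subset of the compact space $\cL(p)$.
\end{lemma}

\begin{proof}
These pairs include the periodic ones, so they are dense. Ergodicity is a $G_\delta$ condition \cite[Proposition 5.1]{ABC}. For $1\le h\le d$, the function
\[
S_h(\mu)=\inf_{n\ge1}\frac1n\int\log\|\wedge^hDf^n\|\,d\mu
\]
is upper semicontinuous. For ergodic $\mu$ it equals the sum of the $h$ largest exponents. Let $s_h(L)$ be the sum of the $h$ largest entries of $L$. Then $S_h(\mu)-s_h(L)$ is upper semicontinuous on $\cL(p)$ and vanishes on a dense set. It is therefore non-negative, and its zero set is a $G_\delta$.
\end{proof}

\subsection{The sets $Z_j$}\label{ss.Z}

Enlarging $\delta_n$ only strengthens the theorem. We may therefore assume that $(\delta_n)$ is non-increasing and that $\delta_n\ge1/(n+1)$.

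Fix $f$, a non-trivial class $H=H(p)$, and $i\in\{1,\dots,k\}$. Put
\[
E=F_1\oplus\dots\oplus F_{i-1},\qquad E'=F_i\oplus\dots\oplus F_k .
\]
There are a continuous quadratic form $Q$ on $TM$, a small number $\rho\in(0,1)$, and neighborhoods $U$ of $H$ and $\cU$ of $f$ with the following properties.
\begin{itemize}
\item[(C1)] Over $H$, the form $Q$ is negative definite on $E$ and positive definite on $E'$.
\item[(C2)] If $g\in\cU$, $x\in U$, $v\in T_xM$, $\|v\|\le\rho$ and $Q(v)\ge0$, then
\[
Q\big(\exp_{g(x)}^{-1}g(\exp_xv)\big)\ge0 .
\]
\end{itemize}
To see this, take a metric adapted to the splitting \cite{G1} and let $Q$ extend $\|v^{E'}\|^2-\|v^E\|^2$. Over $H$, one has $Q(Df\,v)>0$ whenever $v\ne0$ and $Q(v)\ge0$. By compactness this gives (C2). This strict invariance and (C1) are open conditions on $Q$. We may thus take $Q$ in a fixed countable dense family of forms, and $\rho$ rational. We also fix $K\ge1$ such that $\|Dg^{\pm1}\|\le e^K$ for $g\in\cU$.

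For $a\ge0$, set
\[
\beta_n=\min(\rho,\sqrt{\delta_n})\,e^{-an}.
\]
This sequence decreases to $0$. For $g\in\cD$ and $j\ge1$, let $Z_j(g)$ be the set of $x\in M$ for which there is $v\in T_xM$ with
\[
Q(v)\ge0,\qquad \tfrac1j\le\|v\|\le\rho,\qquad d\big(g^nx,g^n(\exp_xv)\big)\le\beta_n\quad\text{for all }n\ge0 .
\]
The sets $Z_j(g)$ increase with $j$. By compactness of the set of admissible vectors,
\begin{equation}\label{e.closed}
\{(g,x):x\in Z_j(g)\}\ \text{is closed, even for the $C^0$ topology on $g$.}
\end{equation}

\begin{lemma}\label{l.reduction}
Let $\mu$ be an ergodic measure on $H$ whose exponents in $E$ are negative. Assume that $\sup_j\mu(Z_j(f))<1$. Then for almost every $x$, every point $y$ with $d(f^nx,f^ny)\le\beta_n$ for all large $n$ belongs to $W^E(x)$.
\end{lemma}

\begin{proof}
Let $Z=H\cap\bigcup_jZ_j(f)$. Since $\beta_n$ decreases, (C2) gives $f(Z)\subset Z$. As $\mu(Z)<1$, ergodicity gives $\mu(Z)=0$. Take $x$ whose forward orbit avoids $Z$ and which satisfies the conclusions of Theorem~\ref{t.abc}.

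Let $y\ne x$ be as in the statement. For large $n$, put $v_n=\exp_{f^nx}^{-1}f^ny$. Then $v_n\neq 0$ and $v_n\to0$. Moreover $Q(v_n)<0$ for large $n$, because otherwise $f^nx\in Z$. If $E=\{0\}$ this is impossible, and the proof is complete.

Otherwise, the angle between $v_n$ and $E$ tends to $0$. Indeed, given $\alpha>0$, domination provides $m$ such that $Df^m$ sends every unit vector at angle at least $\alpha$ from $E$ into a compact subset of $\{Q>0\}$. Since $v_{n+m}=Df^mv_n+o(\|v_n\|)$, the vector $v_n$ cannot have such a direction when $n$ is large.

For every fixed $N$ we deduce
\[
\|v_{n+N}\|\le(1+o(1))\,\|Df^N|_{E(f^nx)}\|\,\|v_n\| .
\]
By Theorem~\ref{t.abc}(1), $\limsup\frac1n\log\|v_n\|$ is at most the largest exponent in $E$. By Theorem~\ref{t.abc}(2), $y\in W^E(x)$.
\end{proof}

\section{Homoclinic Orbits that Permute the Eigendirections}\label{s.model}

\subsection{A linear lemma}

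\begin{lemma}\label{l.linear}
Let $B\in GL(h,\RR)$ have all its eigenvalues on the unit circle.
\begin{enumerate}
\item There are matrices arbitrarily close to $B$, with the same determinant, whose positive and negative powers are bounded.
\item Suppose that $B$ itself has bounded powers, and fix $\eps>0$ and a compact subset of $SL(h,\RR)$. For all large $m$ and every $W$ in that subset,
\[
B^mW=(BC_{m-1})\cdots(BC_0),
\]
where the $C_n\in SL(h,\RR)$ are $\eps$-close to the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $B$ in real block-triangular form, with equal real eigenvalues consecutive. Group the equal real eigenvalues into $2\times2$ diagonal blocks. At most one eigenvalue $1$ and one eigenvalue $-1$ are left over. All $2\times2$ diagonal blocks have determinant $1$ and trace in $[-2,2]$. Perturb them, keeping their determinants, so that their traces are distinct and lie in $(-2,2)$. The resulting matrix has simple spectrum on the unit circle.

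(2) Since $SL(h,\RR)$ is connected, we can write $W=w_{m-1}\cdots w_0$, where the $w_n$ tend to the identity as $m\to\infty$, uniformly on the compact set. Take $C_n=B^nw_nB^{-n}$.
\end{proof}

\subsection{An affine model}

\begin{proposition}\label{p.model}
Let $H(p)$ be a non-trivial class of $f\in\cD$, with finest dominated splitting $F_1\oplus\dots\oplus F_k$. Let $U$ be a neighborhood of $H(p)$ and $V$ an open set meeting $H(p)$. Then there is $f'\in\cD$, arbitrarily $C^1$-close to $f$ and equal to $f$ on the orbit of $p$, with the following properties.
\begin{itemize}
\item[a)] In charts with arbitrarily small domains, $f'$ is linear near the orbit of $p$. For some multiple $\tau$ of the period, $P=Df'^{\,\tau}(p)$ is diagonal, with positive entries in non-decreasing order. The coordinates are grouped into $k$ consecutive \emph{blocks}, which span the continuations of the $F_i(p)$.

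\item[b)] There are $2d$ distinct homoclinic orbits of $p$, contained in $U$ and each meeting $V$. Each of them has two points $u$ and $b=f'^{\,n}(u)$, $n\geq1$, in the chart at $p$. They lie in the unstable and the stable coordinate subspace respectively. The backward orbit of $u$ and the forward orbit of $b$ stay in the linear domains. The map $f'$ is affine, in suitable charts, near each point of the \emph{excursion} from $u$ to $b$.

\item[c)] There is a signed permutation matrix $S$ which permutes cyclically the coordinate axes of each block, such that for small $v$,
\[
f'^{\,n}(u+v)=b+CS^{\pm1}v .
\]
Here $C$ is a positive scalar on each block and may depend on the excursion. The sign is $+$ for $d$ of the excursions and $-$ for the other $d$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\eps>0$. We construct $f'$ at distance $O(\eps)$ from $f$. The constants may depend on the angles between the $F_i$, which are bounded below on $H(p)$.

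\medskip\noindent\emph{Step 1: a periodic orbit without domination.}
Let $l$ and $n_*$ be given by Lemma~\ref{l.bgv}. There are orbits in $\Sigma(p)$ whose periods tend to infinity and which converge to $H(p)$ in the Hausdorff topology. If some $F_i$ had an $l$-dominated splitting over infinitely many of them, it would have one over $H(p)$. This would contradict the definition of the finest splitting. So we can choose $s\in\Sigma(p)$, distinct from the orbit of $p$, meeting $V$, with period larger than $n_*$, and over which no $F_i$ has an $l$-dominated splitting.

Apply Lemma~\ref{l.bgv} to each $F_i$ over $s$. Multiply each perturbed map by a positive scalar to restore its determinant on $F_i$, and then apply Lemma~\ref{l.linear}(1). We obtain linear maps along $s$ which preserve the splitting and are $O(\eps)$-close to $Df$. At a point $s_0\in s$, their return map on $F_i$ is a positive multiple of a map $B_i$ with bounded powers.

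\medskip\noindent\emph{Step 2: linearization at $p$.}
Choose a horseshoe in $H(p)$ containing $p$ and $s$. An arbitrarily small change of the derivative along the orbit of $p$ makes the eigenvalues of its return map simple, with arguments in $\pi\mathbb Q$. A power of the return map is then diagonalizable with positive eigenvalues.

Lemma~\ref{l.franks} gives a diffeomorphism $f_1$ that satisfies (a), is arbitrarily close to $f$, and equals $f$ near $s$. We take it so close that the horseshoe persists inside $U$, together with the dominated splitting over it. We keep the notation $F_i$ for the bundles.

\medskip\noindent\emph{Step 3: the transitions.}
In this horseshoe take a heteroclinic orbit from $p$ to $s$ and one from $s$ to $p$. Cut a long finite piece from each, going from very near $p$ to very near $s_0$, and from very near $s_0$ to very near $p$. Consider the pseudo-orbit made of the past of $p$, the first piece, $m$ turns around $s$, the second piece, and the future of $p$. It has four small jumps.

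By the shadowing lemma it is followed by a homoclinic orbit of $p$. The precision is as good as we wish and does not depend on $m$. In particular this orbit meets $V$. Let $u$ and $b$ be its points corresponding to the start of the first piece and the end of the second.

Along the pseudo-orbit use the following linear maps: $Df_1$ on the two pieces, the maps of Step 1 on $s$, and at each jump an isomorphism close to the identity that respects the splitting. Their product from $T_pM$ to itself preserves each $F_i(p)$. On $F_i(p)$ it is a positive multiple of
\[
T_i'\,B_i^m\,T_i ,
\]
where $T_i$ and $T_i'$ do not depend on $m$.

Take $m$ even, so that the sign of the determinant of this product is independent of $m$. Let $S_i$ be a cyclic permutation of the coordinate vectors of $F_i(p)$. Change the sign of one entry if necessary, so that $\det S_i$ has that same sign. A positive multiple of
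\[
B_i^{-m}(T_i')^{-1}S_i^{\pm1}T_i^{-1}
\]
then has determinant $1$, and it stays in a compact set as $m$ varies. For large $m$, Lemma~\ref{l.linear}(2) lets us insert an $\eps$-small correction at each turn around $s$, so that the product on $F_i(p)$ becomes a positive multiple of $S_i^{\pm1}$. Put $S=\bigoplus_iS_i$.

Transfer these maps to the orbit segment from $u$ to $b$ by identifications close to the identity, using the chart at $p$ at both ends. We obtain linear maps along this segment that are $O(\eps)$-close to $Df_1$ and have product $CS^{\pm1}$.

\medskip\noindent\emph{Step 4: realization.}
Carry out Step 3 for $2d$ large values of $m$ giving distinct homoclinic orbits, $d$ times with each sign. Let $\Gamma$ be the union of these orbits and the orbit of $p$. The finitely many points of the excursions are isolated in $\Gamma$. Apply Lemma~\ref{l.franks} to them, omitting the endpoints $b$, with supports that avoid the rest of $\Gamma$. This gives $f'$.
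\end{proof}

\section{Periodic Orbits that Repel their Neighbors}\label{s.periodic}

We keep the notation of Subsection~\ref{ss.Z}, including the index $i$, the rate $a$ and the constant $K$. Given $\gamma>0$, set
\[
D=1+\lceil 8K/\gamma\rceil,\qquad c=\frac1{5D^d}.
\]

\begin{proposition}\label{p.main}
Assume that all the exponents of $p$ have absolute value larger than $\gamma$, and that its largest exponent in $F_i$ is larger than $-a+\gamma$. Let $j\ge1$, let $V$ be an open set meeting $H(p)$, and let $O$ be a neighborhood of the pair formed by the periodic measure of $p$ and its Lyapunov vector.

Then there is $g\in\cD$, arbitrarily $C^1$-close to $f$, with a hyperbolic periodic orbit $q$ homoclinically related to $p$, such that
\[
q\cap V\ne\emptyset,\qquad(\mu_q,L(\mu_q))\in O,\qquad\mu_q(Z_j(g))<1-c .
\]
\end{proposition}

The constant $c$ does not depend on $j$, on $O$, or on the size of the perturbation.

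\subsection{Building the periodic orbit}

Take $f'$ from Proposition~\ref{p.model}. We choose it so close to $f$ that it lies in $\cU$, the inequalities on the exponents of $p$ persist, and the pair associated to $p$ remains in $O$. We also take the chart at $p$ so small that, throughout its domain, $Q$ is uniformly negative definite on the constant subspace spanned by the first $i-1$ blocks.

As before, $\Gamma$ is the union of the orbit of $p$ and the $2d$ homoclinic orbits. There is $r>0$ such that $f'$ is affine in our charts on the ball of radius $3r$ around each point of $\Gamma$. We take $r$ so small that each endpoint $b$ of an excursion is at distance more than $10r$ from the rest of $\Gamma$. All these objects are now fixed. An integer $t$ will tend to infinity, and ``constant'' will mean independent of $t$.

Label the excursions $-d,\dots,-1,1,\dots,d$, with the sign of the label equal to the sign in Proposition~\ref{p.model}(c). The orbit $q$ will alternate between these excursions and \emph{stays} near the orbit of $p$, in the order
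\[
\text{stay }{-d},\ \text{exc.\ }{-d},\ \dots,\ \text{stay }{-1},\ \text{exc.\ }{-1},\ \text{stay }0,\ \text{exc.\ }1,\ \text{stay }1,\ \dots,\ \text{exc.\ }d,\ \text{stay }d .
\]
The stays $-d$ and $d$ are the same one, called the \emph{long stay}. Stay $\ell$ consists of $2D^{|\ell|}t$ applications of $P$, so it lasts
\[
T_{|\ell|}=2D^{|\ell|}t\tau
\]
iterates. The total duration $T'$ of the other stays is at most $2T_d/(D-1)$. Hence
\begin{equation}\label{e.short}
KT'\le\gamma T_d/4 .
\end{equation}

Consider a stay of $N$ applications of $P$, between the endpoint $b$ of one excursion and the starting point $u$ of the next. We take it to be the linear orbit segment from $b+P^{-N}u$ to $P^Nb+u$. As $t\to\infty$, this segment tends uniformly to $\Gamma$, and its endpoints tend to $b$ and $u$.

To join these segments, compose $f'$ with a diffeomorphism which is a translation on the ball of radius $r$ around each $b$, and the identity outside the balls of radius $2r$. The required translation vectors tend to $0$. So this diffeomorphism can be chosen to tend to the identity in the $C^1$ topology, and to preserve volume if needed.

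We obtain a diffeomorphism $g_0$ with a periodic orbit $q$ following the prescribed itinerary. Near $q$, at a scale independent of $t$, the map $g_0$ is affine with the same linear parts as $f'$. For large $t$, the orbit $q$ lies in $U$ and meets $V$, and its period is at most $2T_d$. Since the excursions have bounded length, $\mu_q$ tends to the periodic measure of $p$.

\subsection{Nearby orbits are expelled}

\begin{lemma}\label{l.expel}
For large $t$, no point in the first half of stay $0$ belongs to $Z_j(g_0)$. Consequently $\mu_q(Z_j(g_0))<1-c$.
\end{lemma}

\begin{proof}
Suppose that such a point $x$ belongs to $Z_j(g_0)$. Let $v$ be as in the definition and put $y=\exp_xv$.

Choose $n_0$ such that $\beta_{n_0}$ is much smaller than the scale at which $g_0$ is affine. It does not depend on $t$. Let $n_1\in[n_0,n_0+\tau]$ be a time at which the orbit of $x$ has completed an application of $P$. For large $t$, at least $T_0/4$ iterates of stay $0$ remain after time $n_1$.

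By (C2), the vector from $g_0^{n_1}x$ to $g_0^{n_1}y$ lies in the cone $\{Q\ge0\}$. Its length is at least $e^{-Kn_1}/j$. By our choice of the chart, and provided $\beta_{n_0}$ is small enough, the coordinate difference
\[
w=g_0^{n_1}y-g_0^{n_1}x
\]
therefore has a coordinate of absolute value at least a constant $\eta>0$ in some block of index $i'\ge i$. The largest exponent of $p$ in that block exceeds $-a+\gamma$.

From time $n_1$ on, the two orbits stay within $\beta_{n_0}$ of each other. Their difference thus evolves exactly by the linear maps of the model. Each stay multiplies each coordinate by a positive factor. Each of the excursions $1,\dots,d$ moves it cyclically inside its block and multiplies it by a non-zero constant. Different coordinates never interact. So there is $\ell\in\{0,\dots,d-1\}$ such that, during stay $\ell$, our coordinate lies on the axis with the largest exponent of its block.

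Let $n$ be the time at which stay $\ell$ ends. If $\ell=0$, then
\[
e^{an}d(g_0^nx,g_0^ny)\ge\mathrm{const}\cdot\eta\,e^{\gamma T_0/4}.
\]
If $\ell\ge1$, the earlier stays shrink the coordinate by at most the factor $e^{-K(T_0+\dots+T_{\ell-1})}$. Since
\[
K(T_0+\dots+T_{\ell-1})\le\frac{KT_\ell}{D-1}\le\frac{\gamma T_\ell}2,
\]
we get
\[
e^{an}d(g_0^nx,g_0^ny)\ge\mathrm{const}\cdot\eta\,e^{\gamma T_\ell/2}.
\]
In both cases the right-hand side tends to infinity with $t$. This contradicts $d(g_0^nx,g_0^ny)\le\beta_n\le e^{-an}$.

The first half of stay $0$ contains $T_0/2$ points, and the period is at most $2D^dT_0$. These points therefore carry mass at least $1/(4D^d)>c$.
\end{proof}

The permutations responsible for Lemma~\ref{l.expel} may have moved the exponents of $q$ by a definite amount. We now restore them at a smaller scale. The symmetry of the itinerary is what allows us to keep $q$ in the homoclinic class while doing so.

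\subsection{Restoring the Lyapunov exponents}

Use the Euclidean structure of the chart at $p$. In each block, and for each $h$, consider the minor of an orthogonal matrix formed from its last $h$ rows and columns. This is an analytic function on the orthogonal group. It is non-zero on the diagonal matrices, which meet both components of that group.

Hence there is an arbitrarily small block-diagonal antisymmetric matrix $\Theta$, independent of $t$, such that none of these minors vanishes for $e^\Theta S$. Put
\[
N_\sigma=e^{\sigma\Theta}S,\qquad\sigma\in[0,1].
\]
Define a path of linear maps along $q$ by changing only the last step of each excursion. In the positive excursions we replace $S$ by $N_\sigma$. In the negative ones we replace $S^{-1}$ by the transpose $N_\sigma^{\top}$. This path starts at $Dg_0$ and stays as close to it as we wish.

Let $x_*$ be the midpoint of the long stay. The return map at $x_*$ is
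\begin{equation}\label{e.return}
C_*\,Y_\sigma Y_\sigma^{\top},\qquad
Y_\sigma=P^{D^dt}N_\sigma P^{2D^{d-1}t}N_\sigma\cdots P^{2Dt}N_\sigma P^{t},
\end{equation}
where $C_*$ is a constant positive scalar on each block. Up to these scalars, its eigenvalues are the squares of the singular values of $Y_\sigma$.

\begin{lemma}\label{l.hyperbolic}
For large $t$, the map \eqref{e.return} is hyperbolic of index $\ind(p)$ for every $\sigma$. Moreover, for $g_0$ the orbit $q$ is homoclinically related to $p$.
\end{lemma}

\begin{proof}
Write $Y_\sigma=P^{D^dt}Y'_\sigma$. Since $N_\sigma$ is orthogonal, \eqref{e.short} gives
\[
\|(Y'_\sigma)^{\pm1}\|\le e^{KT'/2}\le e^{\gamma T_d/8}.
\]
So in each block the ordered singular values of $Y_\sigma$ differ from the entries of $P^{D^dt}$ by a factor at most $e^{\gamma T_d/8}$. Those entries lie outside $[e^{-\gamma T_d/2},e^{\gamma T_d/2}]$. This proves the first assertion.

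For $\sigma=0$ the return map is diagonal. Its stable and unstable spaces are the stable and unstable coordinate subspaces of $P$. Consider a small disc centered at $x_*$ and parallel to the stable subspace. The second half of the long stay contracts it by at least $e^{-\gamma T_d/2}$. The excursions and the other stays expand it by at most $\mathrm{const}\cdot e^{\gamma T_d/4}$. It then re-enters the long stay, again parallel to the stable subspace.

If its radius is a small enough constant, the disc therefore remains in the affine region and is mapped into itself by a contraction. So it lies in $W^s(x_*)$. As $x_*\to p$ when $t\to\infty$, it meets $W^u_{\mathrm{loc}}(p)$ transversally for large $t$. The same argument for $g_0^{-1}$ shows that $W^u(x_*)$ meets $W^s_{\mathrm{loc}}(p)$ transversally.
\end{proof}

\begin{lemma}\label{l.exponents}
For $\sigma=1$, the exponents of the linear maps along $q$ converge, as $t\to\infty$, to the exponents of $p$ for $f'$.
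\end{lemma}

\begin{proof}
Work in one block. Let $\theta_h$ be the product of the $h$ largest entries of $P$ in it, and let $N$ be the total exponent of $P$ in $Y_1$. By submultiplicativity,
\[
\|\wedge^hY_1\|\le\theta_h^N\qquad\text{for every }h.
\]
Call $h$ a \emph{break} if it is $0$, or the dimension of the block, or if the $h$-th and $(h+1)$-st largest entries of $P$ differ. At a break $h\ge1$, the matrix $\theta_h^{-n}\wedge^hP^n$ converges to the orthogonal projection onto the exterior product of the last $h$ coordinate vectors. Hence $\theta_h^{-N}\wedge^hY_1$ converges to that projection multiplied by the $d$-th power of the corresponding minor of $N_1$. This minor is non-zero. So
\[
\tfrac1N\log\|\wedge^hY_1\|\longrightarrow\log\theta_h
\]
at every break.

The function $h\mapsto\log\|\wedge^hY_1\|$ is concave, and $h\mapsto\log\theta_h$ is affine between consecutive breaks. Together with the upper bound, this gives the same limit for all $h$. The period of $q$ is $2N\tau$ plus a constant, so the lemma follows from \eqref{e.return}.
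\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
Fix $t$ large. By Lemma~\ref{l.hyperbolic}, we can apply Lemma~\ref{l.gourmelon} to $g_0$ and the path above. We get $g$, as $C^1$-close to $f$ as required, for which $q$ is homoclinically related to $p$. By Lemma~\ref{l.exponents}, $(\mu_q,L(\mu_q))\in O$.

The map $g$ agrees with $g_0$ on $q$ and outside an arbitrarily small neighborhood of $q$. It can therefore be taken arbitrarily $C^0$-close to $g_0$. By \eqref{e.closed}, the finitely many points of $q$ outside $Z_j(g_0)$ remain outside $Z_j(g)$. Lemma~\ref{l.expel} now gives $\mu_q(Z_j(g))<1-c$.
\end{proof}

\section{Proofs of the Main Results}\label{s.proofs}

\subsection{The residual set of diffeomorphisms}

Choose countably many pairs consisting of an open set $\cW\subset\cD$ and a continuous family of hyperbolic periodic points $(p_g)_{g\in\cW}$, so that every hyperbolic periodic point of every element of $\cD$ occurs in one of them. Consider also the following data:
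\begin{itemize}
\item open sets $V\subset M$ and $O\subset\cM\times\RR^d$, taken from countable bases;
\item a form $Q$ from our countable family;
\item rational numbers $\rho>0$, $a\ge0$ and $c>0$, and an integer $j\ge1$.
\end{itemize}
For each choice, let $\cO$ be the set of $g\in\cW$ having an orbit $q\in\Sigma(p_g)$ with
\[
q\cap V\ne\emptyset,\qquad(\mu_q,L(\mu_q))\in O,\qquad\mu_q(Z_j(g))<1-c .
\]
Hyperbolic periodic orbits and homoclinic relations persist, and their exponents vary continuously. Together with \eqref{e.closed}, this shows that $\cO$ is open.

Let $\cR$ be the complement of the union of the boundaries of these countably many open sets. It is residual. If $f\in\cR$ lies in the closure of one of the sets $\cO$, then $f\in\cO$.

\subsection{Proof of Theorem~\ref{t.main}}

Let $f\in\cR$ and let $H(p)$ be non-trivial. Fix $i$, with the corresponding $Q$, $\rho$ and $K$, and rational numbers $a\ge0$ and $\gamma>0$. Let $\cL'$ be the open subset of $\cL(p)$ defined by
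\[
|L_h|>\gamma\ \text{ for all }h,\qquad L_{\dim(F_1\oplus\dots\oplus F_i)}>-a+\gamma .
\]
For $j\ge1$ and a basic open set $V$ meeting $H(p)$, consider
\begin{equation}\label{e.open}
\{(\mu,L)\in\cL':\ \mu(V)>0\ \text{ and }\ \mu(Z_j(f))<1-c\}.
\end{equation}
This set is open because $Z_j(f)$ is closed.

It is also dense in $\cL'$. Indeed, any non-empty open subset of $\cL'$ contains the pair associated to an orbit $p'\in\Sigma(p)$. Let $O$ be a small basic neighborhood of that pair. Since $H(p')=H(p)$, Proposition~\ref{p.main} applies to $p'$. The relation between $p'$ and $p$ persists under small perturbations, so $f$ lies in the closure of the corresponding set $\cO$. Hence $f\in\cO$, which gives a point of \eqref{e.open} in $O$.

The pairs with exactly $\ind(p)$ negative entries and no zero entry also form an open and dense subset of $\cL(p)$. There are only countably many choices of $i,a,\gamma,j,V$. By Lemma~\ref{l.baire}, the typical $\mu\in\cE(p)$ is therefore hyperbolic of index $\ind(p)$, and it belongs to the set \eqref{e.open} whenever it belongs to $\cL'$. Fix such a measure $\mu$.

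Since $\mu$ has a positive exponent in $F_k$, it belongs to $\cL'$ for $i=k$, $a=0$ and some $\gamma$. So it gives positive mass to every open set meeting $H(p)$. This proves (i). Moreover:

\begin{quote}
$(*)$ If $a\ge0$ is rational and the largest exponent of $\mu$ in $F_i$ exceeds $-a$, then the sets $Z_j(f)$ associated to $i$ and $a$ satisfy $\sup_j\mu(Z_j(f))<1$.
\end{quote}

Take $x$ satisfying the conclusions of Theorem~\ref{t.abc}, and those of Lemma~\ref{l.reduction} for all the countably many pairs $(i,a)$ to which it applies.

To prove (ii), let $a\ge0$ be real and let $F_i$ be the first bundle not contained in $E_a$. The inclusion $W^{E_a}(x)\subset W^s_a(x)$ follows from Theorem~\ref{t.abc}(2).

Conversely, let $y\in W^s_a(x)$. Choose a rational $a'>a$ with $y\in W^s_{a'}(x)$, and consider the sequence $\beta_n$ associated to $i$ and $a'$. Since $\delta_n\ge1/(n+1)$, we have $d(f^nx,f^ny)\le\beta_n$ for all large $n$. The largest exponent of $\mu$ in $F_i$ is at least $-a$, so it exceeds $-a'$. By $(*)$ and Lemma~\ref{l.reduction}, $y\in W^{E_a}(x)$.

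To prove (iii), take $a=0$ and let $F_i$ be the first bundle not contained in $E_0$. Its largest exponent is positive, because $\mu$ is hyperbolic. If $d(f^nx,f^ny)=O(\delta_n)$, then this distance is eventually at most $\min(\rho,\sqrt{\delta_n})=\beta_n$. Again $(*)$ and Lemma~\ref{l.reduction} give $y\in W^{E_0}(x)$.

Finally, inversion is a homeomorphism of $\cD$, and it does not change $\cE(p)$ or its topology. Intersecting the residual sets obtained for $f$ and for $f^{-1}$ completes the proof. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{c.dichotomy}]
Suppose that the splitting exists. For a hyperbolic measure of index $\ind(p)$, the exponents in $E$ are negative and those in $E'$ are positive. Theorem~\ref{t.abc}, applied to $f$ and to $f^{-1}$, gives the first alternative.

Otherwise there is $i$ such that
\[
\dim(F_1\oplus\dots\oplus F_{i-1})<\ind(p)<\dim(F_1\oplus\dots\oplus F_i).
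\]
A typical $\mu\in\cE(p)$ then has exponents of both signs in $F_i$. By Theorem~\ref{t.main}, almost surely $W^s_0(x)$ has dimension $\dim(F_1\oplus\dots\oplus F_{i-1})$, and $W^u_0(x)$ has dimension $\dim(F_{i+1}\oplus\dots\oplus F_k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.trivial}]
Here $k=1$, so $E_0=\{0\}$ for both $f$ and $f^{-1}$, and Theorem~\ref{t.main} gives the first statement. For a generic area-preserving diffeomorphism, the whole surface is a homoclinic class \cite{BC}. An area-preserving surface diffeomorphism with a global dominated splitting is Anosov. The second statement follows.
\end{proof}

\end{document}
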